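# The exponential law for hitting and return times in parabolic dynamical systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that visits to small balls are asymptotically Poisson, uniformly in the centre, for almost every member of two classical families of zero entropy systems. The first consists of Furstenberg's distal transformations of $\mathbb T^d$, $d\ge3$, which may be taken real-analytic. For $d\ge 4$ the rotation numbers for which this happens are exactly those whose denominators satisfy
$$q_{n+1}/q_n^{\,d}\to0 .\tag{$\diamondsuit$}$$
The second consists of the time-one maps of smooth time changes of the horocycle flow of a compact hyperbolic surface. In particular, hitting and return times can be asymptotically exponential at every point of a system with no hyperbolicity at all.

*Keywords:* hitting times, return times, Poisson law, distal systems, horocycle flow.

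## 1. Introduction.

Known limit laws for hitting times to natural shrinking sets are mostly of two kinds. In the presence of some hyperbolicity, the normalized hitting time to a typical ball is asymptotically exponential, and successive visits form a Poisson process (e.g. [D], [CC], [PS]). For circle homeomorphisms [CF], integrable flows [DMS] and cusp excursions of horocycle flows [MP], other laws appear. If arbitrary sets are allowed, every admissible law occurs in every aperiodic ergodic system ([L], [KL]).

Our aim is to show that the exponential law for balls is also the typical behaviour in two standard families of parabolic systems, where nearby orbits separate only polynomially fast.

Let $(X,T,\mu)$ be an ergodic probability preserving system. For $\mu(U)>0$ put $\tau_U(x)=\inf\{k\ge1:T^kx\in U\}$. The distribution functions of the normalized **hitting time** and **return time** are
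$$F_U(t)=\mu(\mu(U)\tau_U\le t),\qquad \tilde F_U(t)=\mu\big(U\cap\{\mu(U)\tau_U\le t\}\big)/\mu(U).$$
They determine each other in the limit:

**Theorem 1** [HLV]. *If $\mu(U_n)\to0$, then $F_{U_n}$ converges weakly if and only if $\tilde F_{U_n}$ does, and the limits satisfy $F(t)=\int_0^t(1-\tilde F(s))\,ds$. In particular, one limit is $1-e^{-t}$ exactly when the other is.*

Now let $X$ be a compact manifold and $\mu$ a smooth measure. We call $T$ **uniformly Poisson** if the following holds for every Riemannian metric and every sequence of balls $U_n$ with arbitrary centres and radii tending to $0$. When $x$ has law $\mu$, the point process
$$\sum_{k\ge1}1_{U_n}(T^kx)\,\delta_{k\mu(U_n)}$$
converges in law to the Poisson process of intensity one on $[0,\infty)$.

For $\alpha$ irrational and $\phi\in C^2(\mathbb T^{d-1},\mathbb R)$, the **Furstenberg transformation** of $\mathbb T^d$ is
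$$T_{\alpha,\phi}(x)=\big(x_1+\alpha,\ x_2+x_1,\ \dots,\ x_{d-1}+x_{d-2},\ x_d+x_{d-1}+\phi(x_1,\dots,x_{d-1})\big).$$
It is distal and minimal, and Lebesgue measure is its only invariant probability [F1]. We write $p_n/q_n$ for the convergents of $\alpha$.

Let $\Gamma$ be a torsion-free cocompact lattice in $G=PSL_2(\mathbb R)$. Let $\nu$ be the Haar probability on $\Gamma\backslash G$, and $y\mapsto yu_t$ the horocycle flow. A smooth function $\phi>0$ defines the **time change** $u^\phi$ by
$$u^\phi_\tau(y)=yu_t\quad\text{when}\quad\tau=\int_0^t\phi(yu_s)\,ds .$$
This flow preserves $\mu=\phi\nu/\int\phi\,d\nu$, has zero entropy, and is mixing [M].

We use **almost every $\phi$** in the sense of prevalence [HSY]. This means that there is a random function $\varphi$ such that, for *every* $\phi_0$, the property holds almost surely for $\phi_0+\varphi$. For time changes, this is required on the event $\phi_0+\varphi>0$. Our $\varphi$ is an explicit Gaussian series, smooth on $\Gamma\backslash G$ and entire on the torus. So on the torus one may work in $C^k$, $2\le k\le\infty$, or among functions analytic in any given strip.

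**Main Theorem.**

*(a) Let $d\ge4$. If $\alpha$ satisfies $(\diamondsuit)$, then $T_{\alpha,\phi}$ is uniformly Poisson for almost every $\phi$. If it does not, then for every $\phi$ the exponential law fails at every centre, for both hitting and return times.*

*(b) Let $d=3$. For Lebesgue almost every $\alpha$, the map $T_{\alpha,\phi}$ is uniformly Poisson for almost every $\phi$.*

*(c) For every $\Gamma$ and almost every smooth $\phi>0$, the map $u_1^\phi$ is uniformly Poisson.*

The closest earlier results are those of Grzegorek and Kupsa [GK] and of Auer [A]. The former construct a symbolic zero entropy process with the exponential law. Auer proves the Poisson law for the product of a skew shift, or of a horocycle map, with a hyperbolic map of large dimension. He also obtains zero entropy examples, which are finitely smooth skew products with a Weyl chamber flow in the fibre. In Auer's examples the independence comes from exponential mixing of all orders in the fibre, and our systems have no such fibre.

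We do not settle the unperturbed cases, in which $\phi$ is constant. Nor do we treat $d=2$, where for Diophantine $\alpha$ every smooth $\phi$ is cohomologous to a constant.

**Corollary 2.** *For the uniformly Poisson maps of the Main Theorem,*
$$\lim_{r\to0}\ \sup_{x\in X}\ \sup_{t\ge0}\ \Big(|F_{B(x,r)}(t)-1+e^{-t}|+|\tilde F_{B(x,r)}(t)-1+e^{-t}|\Big)=0 .$$
*In particular this holds for some real-analytic distal diffeomorphism of $\mathbb T^3$, and for some mixing zero entropy $C^\infty$ diffeomorphism of each $\Gamma\backslash G$.*

The proof uses only correlations of order two. A tiny high frequency perturbation of $\phi$ moves the visits along an approximate Brownian path, and this turns a process with Poissonian pair correlation into a Poisson process. Gaussian concentration then handles all centres and radii at once. The use of infinitely many random parameters to produce Poisson statistics goes back to Sinai's work on lattice points [S]. The principle that random displacements lead to Poisson processes goes back to Doob [Do].

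Section 2 explains condition $(\diamondsuit)$. Section 3 gives a general criterion, which we verify in Sections 4 and 5. The Main Theorem and Corollary 2 are proved in Section 6.

## 2. Extensions of circle rotations.

The golden rotation has piecewise linear limit laws [CF]. It satisfies $(\diamondsuit)$, so by the Main Theorem its typical analytic extension to $\mathbb T^4$ has the exponential law everywhere. If $\alpha$ is too well approximable, however, the rotation remains visible in every extension. Related obstructions appear in [GRS].

**Proposition 3.** *Let $T$ be an ergodic Lebesgue preserving map of $\mathbb T^d$ that acts on $x_1$ as rotation by $\alpha$. If $(\diamondsuit)$ fails, there are radii $r_n\to0$ such that, for every $x$, neither $F_{B(x,r_n)}$ nor $\tilde F_{B(x,r_n)}$ converges to $1-e^{-t}$. The balls here are Euclidean.*

*Proof.* Take a subsequence with $q_{n+1}\ge\epsilon q_n^d$, and put $r_n=\frac1{16}(\epsilon/q_{n+1})^{1/d}$. Then $2r_n\le1/(8q_n)$. A return at time $h$ requires $\|h\alpha\|\le2r_n$.

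Let $q_{n+1}/4<h\le q_{n+1}/2$, and recall that
$$\frac1{2q_nq_{n+1}}<\Big|\alpha-\frac{p_n}{q_n}\Big|<\frac1{q_nq_{n+1}} .$$
If $q_n\nmid h$, then $\|h\alpha\|\ge1/(2q_n)$. If $q_n\mid h$, then $\|h\alpha\|=h|\alpha-p_n/q_n|>1/(8q_n)$. So $h$ is never a return time.

The number $a=q_{n+1}\mu(B(x,r_n))>0$ does not depend on $n$, and $\tilde F_{B(x,r_n)}$ is constant on $[a/4,a/2]$. This proves the claim for return times. Theorem 1 gives it for hitting times. ∎

## 3. Random circle extensions.

Let $Y$ be a compact manifold with a probability $\nu$ preserved by a map or a flow. Write $S_t$ for Birkhoff sums or integrals. Fix $d\ge3$, $\kappa>0$ and measurable functions $\theta_t:Y\to\mathbb T$.

For each centre $c\in Y$, radius $r>0$ and point $y\in Y$, suppose we are given a locally finite set of **passages** $(t,v)\in(0,\infty)\times\mathbb R^{d-1}$, depending measurably on $y$. On $\Omega=(0,\infty)\times\mathbb R^{d-1}\times\mathbb R$, define the point process $\Xi=\Xi^\phi_{c,r}$ whose atoms are
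$$(\kappa r^dt,\ v,\ w),\qquad (t,v)\text{ a passage},\qquad rw\equiv z+\theta_t(y)+S_t\phi(y)\pmod 1 .$$
Here $(y,z)$ has law $\nu\times\mathrm{Leb}$ on $Y\times\mathbb T$. We write $\Xi^{(2)}$ for the counting measure of ordered pairs of distinct atoms.

Fix $\phi_0\in C^2(Y)$, and let $\mathcal K_A$ be the set of $\phi$ with $\int\phi\,d\nu=\int\phi_0\,d\nu$ and $\|\phi-\phi_0\|_{C^2}\le A$. Our first hypothesis concerns pairs.

**(P)** For every $A$ and all compact boxes $Q,Q'\subset\Omega$, uniformly in $c\in Y$ and $\phi\in\mathcal K_A$ as $r\to0$,
$$\mathbb E\,\Xi(Q)=|Q|+o(1),\qquad \mathbb E\,\Xi^{(2)}(Q\times Q')\le|Q||Q'|+o(1).$$

Next let
$$\varphi=\operatorname{Re}\sum_k\sigma_k\zeta_k\Phi_k .$$
The $\Phi_k$ are smooth complex functions of mean zero, the $\sigma_k$ are positive, and $\sum\sigma_k\|\Phi_k\|_{C^2}<\infty$. The real and imaginary parts of all the $\zeta_k$ are independent standard Gaussians.

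**(G)** For all large $m$, with $N=2^m$, there are weights $0\le\varepsilon_k\le\sigma_k$, finitely many of them nonzero, such that $\sum\varepsilon_k\|\Phi_k\|_{C^2}\le N^{-1/4}$. As $m\to\infty$, the vectors $W_t(y)=(\varepsilon_kS_t\Phi_k(y))_k$ satisfy
$$\Delta_m:=\sup_{t,t'\le N}\Big|\operatorname{Re}\langle W_t,W_{t'}\rangle-\frac{\min(t,t')}N\Big|\to0\quad\text{in $\nu$-measure},\tag{G1}$$
$$\sup_{|\xi|=1}\int\sup_{t\le N}|\langle W_t,\xi\rangle|^2\,d\nu=o(1/m).\tag{G2}$$

**Proposition 4.** *Assume (P) and (G), and let $\mathcal N_j\subset Y$ be finite sets with $\#\mathcal N_j\le j^{O(1)}$. Almost surely, $\phi=\phi_0+\varphi$ has the following property. For every choice of $c_j\in\mathcal N_j$, the processes $\Xi^\phi_{c_j,1/j}$ converge in law to the Poisson process on $\Omega$ with Lebesgue intensity.*

For a nonnegative $f\in C_c^\infty(\Omega)$, put $g=1-e^{-f}$ and $\Pi=\exp(-\int g)$. We need the following:

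**Lemma 5.** *Let $\Xi$ be a point process on $\Omega$ with Lebesgue mean measure and $\mathbb E\,\Xi^{(2)}\le\mathrm{Leb}\otimes\mathrm{Leb}$. Let $B$ be an independent Brownian motion, and let $\Xi^K$ be the image of $\Xi$ under $(\tau,v,w)\mapsto(\tau,v,w+KB_\tau)$. Then for $K>0$,*
$$|\mathbb Ee^{-\Xi^K(f)}-\Pi|\le C_fK^{-1/4}.$$

*Proof.* We may assume $K\ge1$. The hypotheses give $\operatorname{Var}\Xi(F)\le\int F^2$ for integrable $F\ge0$. They also hold for $\Xi^K$, since the displacement preserves Lebesgue measure.

Cut the time range of $f$ into $M$ equal intervals $(s_{i-1},s_i]$. Let $f_i,g_i$ be the corresponding restrictions of $f,g$, and put $\Lambda_i=e^{-\Xi^K(f_1+\dots+f_i)}$. By Bonferroni's inequalities,
$$0\le e^{-\Xi^K(f_i)}-1+\Xi^K(g_i)\le(\Xi^K)^{(2)}(g_i\otimes g_i),$$
and the right side has mean $O(M^{-2})$.

Condition on $\Xi$ and on $B|_{[0,s_{i-1}]}$, which together determine $\Lambda_{i-1}$. The conditional mean of $\Xi^K(g_i)$ is $\Xi(F)$. Here $F$ is obtained by convolving $g_i$ in $w$ with the Gaussian of variance $K^2(\tau-s_{i-1})$, and translating in $w$ by $KB_{s_{i-1}}$. The function $F$ is independent of $\Xi$, and
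$$\int F=\int g_i,\qquad\int F^2\le C\int_{s_{i-1}}^{s_i}\frac{d\tau}{K\sqrt{\tau-s_{i-1}}}\le \frac CK .$$
Therefore
$$\mathbb E\Lambda_i=\Big(1-\int g_i\Big)\mathbb E\Lambda_{i-1}+O(M^{-2}+K^{-1/2}).$$
Iterating gives $\mathbb E\Lambda_M=\Pi+O(M^{-1}+MK^{-1/2})$. Take $M=\lceil K^{1/4}\rceil$. ∎

*Proof of Proposition 4.* Fix $f$ as above, supported in $\{\tau\le\tau_0\}$, and put
$$\mathcal L_{c,r}(\phi)=\iint e^{-\Xi^\phi_{c,r}(f)}\,d\nu\,dz .$$
Let $N=2^m$ be the least power of two with $\kappa r^dN\ge\tau_0$.

Let $V(y)$ be $r$ times the number of passages for which $(\kappa r^dt,v)$ lies in the projection of $\operatorname{supp}f$. It is bounded by the conditional mean of $\Xi(Q)$ given $y$, for a fixed box $Q$. So (P) gives $\|V\|_{L^2(\nu)}\le C$ for small $r$.

For fixed $K\ge1$, consider the perturbation
$$\psi=Kr\operatorname{Re}\sum_k\varepsilon_k\zeta_k'\Phi_k ,$$
where $\zeta'$ is an independent copy of $\zeta$, with probability $\mathbb P'$ and expectation $\mathbb E'$. Replacing $\phi$ by $\phi+\psi$ adds $KZ_t$ to the $w$-coordinate of each atom coming from a passage at time $t$. Given $y$, the process $Z_t=\operatorname{Re}\sum_k\zeta'_kW_{t,k}$ is centred Gaussian, with covariance $\operatorname{Re}\langle W_t,W_{t'}\rangle$.

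**(I) The mean.** We claim that
$$\limsup_{r\to0}\ \sup_{c,\ \phi\in\mathcal K_A}\big|\mathbb E'\mathcal L_{c,r}(\phi+\psi)-\Pi\big|\le C_fK^{-1/4}.$$
Take a sequence of triples $(r,c,\phi)$ realizing the upper limit. By (P) the processes $\Xi^\phi_{c,r}$ are tight. So we may assume that they converge in law to some $\Xi_\infty$, and that $\kappa r^dN\to\vartheta\in[\tau_0,2\tau_0]$. By uniform integrability and Fatou's lemma, $\Xi_\infty$ satisfies the hypotheses of Lemma 5.

Let $\chi:\mathbb R\to[0,1]$ be continuous, compactly supported, and equal to $1$ on $[-R,R]$. Replace $\Xi^{\phi+\psi}(f)$ by
$$\sum\chi(w)f(\tau,v,w+KZ_t),$$
summed over the atoms of $\Xi^\phi$. On $\{\Delta_m\le1\}$ we have $\operatorname{Var}Z_t\le2$. Integrating over $z$ shows that the mean error on this set is at most $C\|V\|_1\,\mathbb P(\sqrt2K|B_1|\ge R-C)$. This tends to $0$ as $R\to\infty$, uniformly in $r$. The same truncation can be made for the Brownian displacement of $\Xi_\infty$.

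After truncation only atoms in a fixed compact set matter, and their number is tight. For a bounded number of atoms, the Gaussian expectation of $\exp(-\sum\chi f)$ is uniformly continuous in the covariance matrix. By (G1) we may therefore replace $Z_t$ by $B_{\tau/\vartheta}$, with error $o(1)$. The resulting Gaussian expectation is a bounded, vaguely continuous function of the configuration.

Letting $r\to0$ and then $R\to\infty$, we obtain
$$\mathbb E'\mathcal L_{c,r}(\phi+\psi)\to\mathbb E\exp\big(-\Xi_\infty^{K/\sqrt\vartheta}(f)\big).$$
Lemma 5 proves the claim.

**(II) Concentration.** Changing $\zeta'$ by a vector $\xi$ changes $Z_t$ by at most $|\langle W_t,\bar\xi\rangle|$. Integrating first over $z$, we see that $\mathcal L_{c,r}(\phi+\psi)$ changes by at most
$$CK\int V\,\sup_{t\le N}|\langle W_t,\bar\xi\rangle|\,d\nu\le K|\xi|\cdot o(m^{-1/2}),$$
by the Cauchy–Schwarz inequality and (G2). A $\lambda$-Lipschitz function of a standard Gaussian vector deviates from its mean by more than $\delta$ with probability at most $2e^{-\delta^2/2\lambda^2}$. Since $m\asymp\log(1/r)$, for all $\delta,b>0$ we get
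$$\mathbb P'\big(|\mathcal L_{c,r}(\phi+\psi)-\mathbb E'\mathcal L_{c,r}(\phi+\psi)|>\delta\big)=O(r^b),$$
uniformly in $c$ and $\phi$.

**(III) Conclusion.** Fix $A>1$ and $\delta>0$. Choose $K$ so that the bound in (I) is less than $\delta$, and let $r=1/j$ with $j\ge K$.

Since $Kr\varepsilon_k\le\sigma_k$, the function $\varphi$ has the law of $\varphi'+\psi$. Here $\varphi'$ is independent of $\psi$ and has coefficients $(\sigma_k^2-K^2r^2\varepsilon_k^2)^{1/2}$. Markov's inequality gives
$$\mathbb P(\|\psi\|_{C^2}>1)\le CKrN^{-1/4}.$$
If $\|\varphi'+\psi\|_{C^2}\le A-1$ and $\|\psi\|_{C^2}\le1$, then $\phi_0+\varphi'\in\mathcal K_A$. Conditioning on $\varphi'$ and applying (I) and (II), we find for large $j$ that
$$\mathbb P\Big(\|\varphi\|_{C^2}\le A-1,\ \max_{c\in\mathcal N_j}|\mathcal L_{c,1/j}(\phi_0+\varphi)-\Pi|>2\delta\Big)=O\big(j^{-1-d/4}+j^{-b}\,\#\mathcal N_j\big).$$
This is summable when $b$ is large. Apply the Borel–Cantelli lemma, and let $A\to\infty$ and $\delta\to0$. Almost surely, the Laplace functionals then converge to $\Pi$ for all $f$ in a countable dense family, uniformly over $\mathcal N_j$. With the first moment bound in (P), this gives convergence in law. ∎

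In both examples, (P) will come from a shearing argument in the spirit of [M]. Let $\Theta$ be a $C^1$ function on an interval $\mathcal J$ with $|\Theta'|=(1+o(1))h$, and let $F\ge0$ be $1$-periodic. A change of variable gives
$$\int_{\mathcal J}F\circ\Theta\le(1+o(1))\big(|\mathcal J|+1/h\big)\int_0^1F .\tag{$\star$}$$

For boxes $Q=I_0\times\dots\times I_d$ and $Q'=I_0'\times\dots\times I_d'$, put $\ell(\tau)=|I_0\cap(I_0'-\tau)|$. Since $\int_{\mathbb R}\ell=|I_0||I_0'|$, symmetry reduces the second part of (P) to the following. The mean number of pairs whose atom in $Q$ comes before their atom in $Q'$ is at most
$$\prod_{i=1}^d|I_i||I_i'|\ \int_0^\infty\ell+o(1).\tag{$\star\star$}$$
In our examples, two distinct atoms in a compact set have different times once $r$ is small.

## 4. Furstenberg transformations.

Let $Y=\mathbb T^{d-1}$, and let $R$ be the map induced by $T=T_{\alpha,\phi}$ on the first $d-1$ coordinates. The passages are the pairs $(n,v)$ with $n\ge1$ and $R^ny=c+rv$. Take $\kappa=1$ and $\theta_n(y)=\sum_{k<n}(R^ky)_{d-1}$. The atoms of $\Xi$ are then the points $(r^dn,p)$, $p\in\mathbb R^d$, such that $T^n(y,z)=(c,0)+rp$.

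**Lemma 6.** *If $d\ge3$ and $\alpha$ satisfies $(\diamondsuit)$, then (P) holds.*

*Proof.* The first moment follows from invariance of Lebesgue measure. Let $U=\prod U_i$ and $U'=\prod U_i'$ be the boxes in $\mathbb T^d$ corresponding to $Q$ and $Q'$. The left side of $(\star\star)$ is at most
$$\sum_{1\le h\le Cr^{-d}}r^{-d}\big(\ell(r^dh)+o(1)\big)\,\mu(U\cap T^{-h}U').$$
Only those $h$ with $\|h\alpha\|\le C_0r$ contribute, and they are large when $r$ is small.

Write $(T^hx)_i=x_i+s_i(x_1,\dots,x_{i-1})$. We have $\partial_{i-1}s_i=h$ for $2\le i<d$, and
$$\partial_{d-1}s_d=h+S_h(\partial_{d-1}\phi)=(1+o(1))h .$$
The last estimate is uniform on $\mathcal K_A$, because $R$ is uniquely ergodic and $\mathcal K_A$ is precompact in $C^1$. Put
$$G_i(s)=|U_i\cap(U_i'-s)|+h^{-1}1_{\{U_i\cap(U_i'-s)\ne\emptyset\}} .$$
Integrate successively over $x_d,x_{d-1},\dots,x_1$, using $(\star)$ at each step after the first. This gives
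$$\mu(U\cap T^{-h}U')\le(1+o(1))\,G_1(h\alpha)\prod_{i=2}^d\big(|U_i||U_i'|+O(r/h)\big).$$

*Short lags, $h\le r^{-2}$.* The last bound is $O(r^{d-1}(r+1/h)^d)$. Let $q$ be the least positive integer with $\|q\alpha\|\le2C_0r$. It is a denominator $q_n$, and $\|q_n\alpha\|>1/(2q_{n+1})$. Hence $(\diamondsuit)$ gives $1/r=o(q^d)$. The contributing $h$ are at least $q$, and are $q$-separated. Their total contribution is therefore
$$O\big(r^{d-3}/q+r^{-1}q^{-d}\big)=o(1).$$

*Long lags, $h>r^{-2}$.* Here $O(r/h)=o(r^2)$. Moreover $G_1$ is bounded by a function independent of $h$, with integral $|U_1||U_1'|+O(r^3)$ and variation $O(r)$.

Choose the denominator $q'=q_n$ with $q_n\le\epsilon r^{-d}<q_{n+1}$. If $\epsilon\to0$ slowly enough, $(\diamondsuit)$ gives $q'r\to\infty$, while $q'r^d\to0$. By the Denjoy–Koksma inequality, the average of $G_1(h\alpha)$ over $q'$ consecutive values of $h$ is at most $|U_1||U_1'|+o(r^2)$. On such a block, $\ell(r^dh)$ varies by $o(1)$. Summing over blocks gives $(\star\star)$. ∎

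We now define $\varphi$. Write $e(x)=e^{2\pi ix}$, and put
$$(\eta_0,\eta_1,\eta_2)=\begin{cases}(\alpha,x_1,x_2)&\text{if }d=3,\\ (x_1,x_2,x_3)&\text{if }d\ge4.\end{cases}$$
For coprime pairs $k=(k_1,k_2)$ with $0\le k_1<k_2/2$, let
$$\Phi_k=e(k_1\eta_1+k_2\eta_2),\qquad\sigma_k=k_2^{-k_2}.$$
Then $\varphi$ is almost surely entire.

**Lemma 7.** *Condition (G) holds for every $\alpha$ if $d\ge4$, and for almost every $\alpha$ if $d=3$.*

*Proof.* Let $J=\lfloor m/(3\log m)\rfloor$, and let $D\asymp J^2$ be the number of indices with $k_2\le J$. Give these indices the weight $\varepsilon_k=(DN)^{-1/2}$, and the others weight zero. Since $J^{-J}\ge e^{-m/3}\ge N^{-1/2}$, the size conditions in (G) hold.

Up to a unimodular factor independent of $\eta$,
$$\Phi_k\circ R^n=e\Big(k_2\eta_2+(k_1+nk_2)\eta_1+\big(nk_1+\tbinom n2k_2\big)\eta_0\Big).$$
Let $\mathbf E$ denote the average over $\eta\in\mathbb T^3$. Two facts follow.

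(i) For each $\alpha$, the functions $\Phi_k\circ R^n$ are orthonormal in $L^2(\nu)$.

(ii) The functions $\Phi_k\circ R^n\cdot\overline{\Phi_k\circ R^{n'}}$, indexed by $(k,n,n')$ with $n\ne n'$, are orthonormal for $\mathbf E$.

To see (ii), note that the $\eta_1$-frequency is $(n-n')k_2\ne0$. The ratio of the $\eta_0$-frequency to it is $k_1/k_2+(n+n'-1)/2$. Since $0\le k_1/k_2<1/2$, these two numbers determine $k$, $n$ and $n'$.

Let $M\in[m^4,2m^4)$ be a power of two, and round each $t\le N$ down to a multiple $[t]$ of $N/M$. Put
$$\rho=\sup_t|W_t-W_{[t]}|,\qquad\delta=\sup_{t,t'}\big|\langle W_{[t]},W_{[t']}\rangle-\min([t],[t'])/N\big| .$$
We estimate both by the dyadic method of Rademacher and Menshov.

By (ii), the sum $S_I\Phi_k$ over an interval $I$ satisfies $\mathbf E|S_I\Phi_k|^4\le2|I|^2$. So its maximum over the dyadic intervals of length $2^l$ in $[0,N)$ has $L^4$ norm at most $(2N2^l)^{1/4}$. Summing over $2^l\le N/M$ gives
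$$\Big\|\sup_t|S_t\Phi_k-S_{[t]}\Phi_k|\Big\|_4\le C(N^2/M)^{1/4}.$$
By Minkowski's inequality, $\mathbf E\rho^4\le C/M$.

The difference defining $\delta$ is $(DN)^{-1}$ times the sum of the functions in (ii) over $n<[t]$ and $n'<[t']$. This rectangle is a disjoint union of dyadic rectangles, at most one of each of $O(\log^2M)$ shapes. For each shape, the mean squares of the normalized sums over all rectangles of that shape add up to at most $1/D$. Hence $\mathbf E\delta^2\le C(\log M)^4/D$.

It follows that $\sum_m\mathbf E(\delta^2+m^2\rho^4)<\infty$. Therefore
$$\int(\delta^2+m^2\rho^4)\,d\nu\to0,$$
for every $\alpha$ if $d\ge4$, and for almost every $\alpha$ if $d=3$. Now (G1) follows from
$$\Delta_m\le\delta+1/M+2\rho\sqrt{1+\delta}+\rho^2 .$$
For $|\xi|=1$, fact (i) and the same decomposition in one variable give
$$\int\sup_t|\langle W_{[t]},\xi\rangle|^2\,d\nu\le C(\log M)^2/D=o(1/m).$$
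Since also $\int\rho^2\,d\nu=o(1/m)$, we obtain (G2). ∎

## 5. Horocycle flows.

Let $Y=\Gamma\backslash G$, $d=3$ and $\theta_t=0$. Put
$$u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad\bar u_b=\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad a_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},$$
so that $a_su_t=u_{e^st}a_s$. Write $\dot\phi(y)=\frac d{ds}\phi(ya_s)|_{s=0}$. Define $\kappa$ by $d\nu=\kappa e^s\,db\,ds\,dt$ in the coordinates $\bar u_ba_su_t$.

The passages are the pairs $(t,(b,s)/r)$ with $t>0$ and $yu_t=c\bar u_ba_s$, where $|b|$ and $|s|$ are less than a small fixed constant. We use unique ergodicity of the horocycle flow [F2] throughout.

**Lemma 8.** *If $\bar\phi:=\int\phi_0\,d\nu>0$, then (P) holds.*

*Proof.* By invariance of $\nu$, the mean measure of the triples $(t,b,s)$ is $\kappa e^s\,dt\,db\,ds$. This gives the first moment.

Put $g(\theta)=|rI_3\cap(rI_3'-\theta)|$ for $\theta\in\mathbb T$. The left side of $(\star\star)$ equals
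$$r^{-3}\int_{rI_1\times rI_2}\sum_h\ell(\kappa r^3h)\,g(\Theta)\,e^s\,db\,ds,\qquad\Theta=S_h\phi(c\bar u_ba_s).$$
The sum runs over those $h>0$ for which some $(b',s')\in rI_1'\times rI_2'$ satisfies
$$\gamma:=\bar u_ba_su_ha_{-s'}\bar u_{-b'}\in c^{-1}\Gamma c .$$

For a matrix with $\gamma_{12}>0$, use the coordinates $H=\gamma_{12}$, $\beta=\gamma_{22}/H$ and $\beta'=-\gamma_{11}/H$. With $p=e^{(s-s')/2}$, multiplying out gives
$$H=he^{(s+s')/2},\qquad\beta=b+\frac1{pH},\qquad\beta'=b'-\frac pH,\qquad\operatorname{tr}\gamma=p+p^{-1}+H(b-b').$$
Nontrivial elements of $\Gamma$ have $|\operatorname{tr}|\ge2+\epsilon_0$ for some $\epsilon_0>0$. Hence $H\ge1/(Cr)$, and $\beta,\beta'=O(r)$.

*The contribution of one $\gamma$.* The corresponding solutions are parametrized by $(s,s')$, and $|\partial b/\partial s'|=1/(2pH)$. On a line $s-s'=\text{const}$, both $b$ and $p$ are constant, and
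$$\Theta=e^{-s}\int_0^{pH}\phi(c\bar u_bu_ta_s)\,dt .$$
Along this line, therefore,
$$\frac{d\Theta}{ds}=S_h(\dot\phi-\phi)(c\bar u_ba_s)=-(1+o(1))\,\bar\phi H ,$$
uniformly on $\mathcal K_A$. Applying $(\star)$ on each line, we bound the contribution of $\gamma$ by
$$\frac r{2H}\,\big(\ell(\kappa r^3H)+o(1)\big)\,\Big(|I_2||I_2'|+O\big(\tfrac1{rH}\big)\Big)\,|I_3||I_3'| .$$
The contribution vanishes unless $H\le Cr^{-3}$, $\beta\in rI_1+O(1/H)$ and $\beta'\in rI_1'+O(1/H)$.

*Counting the $\gamma$.* For bounded intervals $I,I'$ we have, uniformly in $c$ as $L\to\infty$,
$$\#\{\gamma\in c^{-1}\Gamma c:\ \beta\in I,\ \beta'\in I',\ 0<H\le L\}=(\kappa+o(1))|I||I'|L^2 .$$
This is the standard counting argument by mixing [EM], which we recall. Haar measure is $2\kappa H\,d\beta\,d\beta'\,dH$. By the trace bound, only $O(1)$ of the elements have $H\le1$. For $H\ge1$, multiplication on either side by an element $\epsilon$-close to the identity changes $\beta$, $\beta'$ and $\log H$ by $O(\epsilon)$. Let $F_c$ be an $\epsilon$-bump of integral one at $c$. Up to $O(1)$, the count lies between the integrals of $g\mapsto\langle F_c(\cdot\,g),F_c\rangle$ over a slightly smaller and a slightly larger region. By the Howe–Moore theorem this function tends to $1$ at infinity, uniformly in $c$. Letting $\epsilon\to0$ proves the formula.

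Conjugation by $a_{\log r}$ sends $(\beta,\beta',H)$ to $(\beta/r,\beta'/r,rH)$. So the number of $\gamma$ with $\beta\in rI$, $\beta'\in rI'$ and $H\le L$ is $(\kappa+o(1))|I||I'|(rL)^2$ as $rL\to\infty$. It is $O((rL)^2)$ whenever $L\ge1/(Cr)$.

Thus the $\gamma$ with $H\le\epsilon r^{-3}$ contribute $O(\epsilon)$. By partial summation, the others contribute at most
$$\kappa r^3\prod_{i=1}^3|I_i||I_i'|\int_0^\infty\ell(\kappa r^3H)\,dH+o(1).$$
This is $(\star\star)$. ∎

To define $\varphi$, take a real orthonormal basis of Laplace eigenfunctions $f_k$ on $\Gamma\backslash\mathbb H$, with eigenvalues $\frac14+\lambda_k^2$. Keep those with $\lambda_k\ge1$, and lift them to $Y$. Put
$$\Phi_k=f_k+\frac{\dot f_k-f_k/2}{i\lambda_k},\qquad\sigma_k=\exp(-\lambda_k^{1/7}).$$
By Weyl's law and Sobolev's inequality, $\varphi$ is almost surely smooth.

**Lemma 9.** *Condition (G) holds.*

*Proof.* Fix a nonnegative $\omega\in C_c^\infty((1,2))$ with $\int\omega^2=\pi/2$. Put
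$$J=m^6,\qquad\omega_k=\omega(\lambda_k/J),\qquad\varepsilon_k=(JN)^{-1/2}\omega_k .$$
The size conditions in (G) hold for large $m$.

We use the following consequence of the semiclassical functional calculus [Z, Chapter 14]. For $F\in C_c^\infty((0,\infty))$, the kernel
$$J^{-2}\sum_kF(\lambda_k/J)f_k(p)f_k(p')$$
is $O((1+J\operatorname{dist}(p,p'))^{-2})$, and each derivative costs a factor $J$. In normal coordinates rescaled by $J$, it converges with all derivatives, uniformly in the base point, to $(2\pi)^{-2}\int F(|\eta|)e^{i\eta\cdot(p-p')}\,d\eta$. In particular, at every point,
$$\sum_k\omega_k^2\,(f_k^2+|\Phi_k|^2)\le CJ^2 .$$

**(I) Smooth cutoffs.** For a bounded compactly supported function $F$ on $\mathbb R$, set
$$\mathbf W(F)=\Big(J^{-1/2}\omega_k\int F(t)\,\Phi_k(yu_t)\,dt\Big)_k .$$
Let $\chi,\tilde\chi$ be real, supported in $[-1,2]$, and range over a bounded subset of $C^2$. We claim that, uniformly in $y$ and $L\ge1$ as $J\to\infty$,
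$$L^{-1}\operatorname{Re}\big\langle\mathbf W(\chi(\cdot/L)),\mathbf W(\tilde\chi(\cdot/L))\big\rangle=\int\chi\tilde\chi+o(1).\tag{$\star\star\star$}$$

We use a differential equation along the geodesic flow, an idea familiar from [R]. For $g\in Y$ put
$$V_k(s)=e^{-s/2}\int\chi(x)\Phi_k(gu_xa_s)\,dx,\qquad\mathbf V_\chi(s)=(J^{-1/2}\omega_kV_k(s))_k .$$
If $e^{-s}=L$ and $y=ga_s$, then $\mathbf V_\chi(s)=L^{-1/2}\mathbf W(\chi(\cdot/L))$.

Since $u_xa_s\cdot i=x+ie^s$, the eigenvalue equation for $f_k(gu_xa_s)$ reads
$$(e^{2s}\partial_x^2+\partial_s^2-\partial_s)f_k=-(\tfrac14+\lambda_k^2)f_k .$$
Integrating against $\chi$ gives
$$V_k'=i\lambda_kV_k-\frac{e^{3s/2}}{i\lambda_k}\int\chi''(x)f_k(gu_xa_s)\,dx .$$
Fix $s_0\ge0$ such that $3e^{-s_0}$ is less than the injectivity radius of the surface. The function $e^{3s/2}$ is integrable on $(-\infty,s_0]$. So for all $s\le s_0$, Minkowski's inequality and the pointwise bound give
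$$\mathbf V_\chi(s)=\operatorname{diag}\big(e^{i\lambda_k(s-s_0)}\big)\,\mathbf V_\chi(s_0)+O(J^{-1/2}).$$
The diagonal matrix is unitary and independent of $\chi$. It therefore suffices to compute the inner product at $s=s_0$.

There $x\mapsto gu_xa_{s_0}\cdot i$ is a short embedded curve of speed $e^{-s_0}$, and $\dot f_k$ is the normal derivative along it. By the kernel estimates, the function
$$J^{-2}\sum_k\omega_k^2\operatorname{Re}\big(\Phi_k(gu_xa_{s_0})\overline{\Phi_k(gu_{x'}a_{s_0})}\big)$$
of the variable $\xi=Je^{-s_0}(x-x')$ is $O((1+|\xi|)^{-2})$. It converges to
$$k(\xi)=(2\pi)^{-2}\int_{\mathbb R^2}\omega^2(|\eta|)\Big(1+\frac{\eta_2^2}{|\eta|^2}\Big)e^{i\xi\eta_1}\,d\eta .$$
By Fourier inversion, $\int k=\frac2\pi\int\omega^2=1$. Dominated convergence now gives $(\star\star\star)$.

**(II) Sharp cutoffs.** Let $\varrho$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put $\chi_0=\varrho(2\,\cdot)-\varrho$.

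For $L\ge1$, telescoping writes $1_{[0,\infty)}-\varrho(\cdot/L)$ as the sum of the functions $\chi_0(2^l\cdot/L)$ with $l\ge0$ and $L/2^l\ge2$, plus a bounded function supported in $[-2,2]$. By $(\star\star\star)$ and the pointwise bound,
$$\big|\mathbf W\big(1_{[0,\infty)}-\varrho(\cdot/L)\big)\big|\le C(\sqrt L+\sqrt J).$$
The same holds for every translate, since $y$ is arbitrary.

Fix a small $\epsilon>0$, and put $\chi_\tau(x)=\varrho(x/\epsilon)-\varrho((x-\tau)/\epsilon)$ for $0\le\tau\le1$. Taking $L=\epsilon N$ at both endpoints of $[0,t]$, we obtain
$$W_t=N^{-1/2}\mathbf W(1_{[0,t]})=N^{-1/2}\mathbf W\big(\chi_{t/N}(\cdot/N)\big)+O\big(\sqrt\epsilon+\sqrt{J/N}\big).$$
Also $\int\chi_\tau\chi_{\tau'}=\min(\tau,\tau')+O(\epsilon)$. Apply $(\star\star\star)$ with $L=N$, and let $m\to\infty$ and then $\epsilon\to0$. This gives $\Delta_m\to0$ uniformly on $Y$, which proves (G1).

**(III) The maximal inequality.** For $|\xi|=1$ we have $\langle W_t,\xi\rangle=(JN)^{-1/2}S_t\Psi$, where
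$$\Psi=\sum_k\bar\xi_k\omega_k\Phi_k,\qquad\|\Psi\|_2\le C,\qquad\|\Psi\|_\infty\le CJ .$$
The vector $\Psi$ lies in a sum of principal series representations, and its $SO(2)$-translates span a space of dimension at most three. The Harish-Chandra bound for tempered representations [CHH] gives
$$|\langle\Psi(\cdot\,u_t),\Psi\rangle|\le C\,\frac{\log(2+|t|)}{1+|t|}.$$
Hence $\|S_I\Psi\|_2^2\le Cm^2|I|$ for every interval $I\subset[0,N]$. Decomposing $[0,\lfloor t\rfloor]$ into dyadic intervals yields
$$\Big\|\sup_{t\le N}|S_t\Psi|\Big\|_2^2\le C(m^4N+J^2).$$
The left side of (G2) is thus $O(m^4/J+J/N)=O(m^{-2})$. ∎

## 6. Proof of the Main Theorem.

The negative statement in (a) is Proposition 3. Almost every $\alpha$ satisfies $(\diamondsuit)$ with $d=3$. So in all the remaining cases, Lemmas 6–9 provide (P) and (G). In (c) we may assume $\int\phi_0\,d\nu>0$, since otherwise $\phi_0+\varphi$ is never positive.

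Choose $j^{-2}$-dense sets $\mathcal N_j\subset Y$ of polynomial cardinality. Fix $\phi=\phi_0+\varphi$ satisfying the conclusion of Proposition 4, with $\phi>0$ in case (c).

Let $U_n$ be balls, for any Riemannian metric, whose radii $r_n$ tend to $0$. It is enough to find, in every subsequence, a further subsequence along which the visits converge to a Poisson process. So we may assume that the centres converge and that $j=\lceil1/r_n\rceil$ is strictly increasing. Put $r=1/j$. The mean number of visits before normalized time $\epsilon$ is at most $\epsilon$, so it suffices to prove convergence on $(0,\infty)$.

**(I) The torus.** The map $T_{\alpha,\phi}$ commutes with translations of $x_d$. After such a translation, the centre of $U_n$ is within $j^{-2}$ of a point $(c,0)$ with $c\in\mathcal N_j$.

In the chart $p\mapsto(c,0)+rp$, the set $U_n$ lies between $(1-o(1))\mathcal E$ and $(1+o(1))\mathcal E$, for a fixed ellipsoid $\mathcal E$. In particular $\mu(U_n)\sim r^d|\mathcal E|$.

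With probability tending to one on bounded time intervals, the visits to $U_n$ are therefore the atoms of $\Xi^\phi_{c,r}$ in $(0,\infty)\times\mathcal E$. Their normalized times are asymptotic to $|\mathcal E|\tau$. By Proposition 4 these converge to a Poisson process of intensity one. This proves (a) and (b).

**(II) Time changes.** Take $c\in\mathcal N_j$ within $j^{-2}$ of the centre of $U_n$. We first show that the conclusion of Proposition 4 persists when $y$ has law $\mu$ instead of $\nu$.

For a test function $f$, put $F(y)=\int e^{-\Xi^\phi_{c,r}(f)}\,dz$. Replacing $y$ by $yu_s$ shifts all passage times by $s$, and otherwise amounts to a translation of $z$. So the first moment bound gives $\|F(\cdot\,u_s)-F\|_{L^1(\nu)}=O(r^3)$ for bounded $s$. Hence, for each fixed $L$,
$$\int F\phi\,d\nu=\int F(y)\Big(\frac1L\int_0^L\phi(yu_{-s})\,ds\Big)d\nu(y)+o(1).$$
The inner average tends uniformly to $\bar\phi$ as $L\to\infty$. Thus $\int F\,d\mu-\int F\,d\nu\to0$, as required.

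Now let $y$ have law $\mu$, and let $z$ be uniform in $[0,1)$. Then $x=u^\phi_{-z}(y)$ also has law $\mu$. Near $c$, use the chart
$$(v,w)\mapsto u^\phi_{-rw}(c\bar u_ba_s),\qquad(b,s)=rv .$$
On compact sets, $\mu$ has density $(1+o(1))\kappa r^3/\bar\phi$ in this chart. As before, $U_n$ is asymptotic to a fixed ellipsoid $\mathcal E$.

The point $u^\phi_k(x)$ has coordinates $(v,w)$ exactly when there is a passage $(t,v)$ with
$$rw=z+S_t\phi(y)-k .$$
So the visits again correspond to the atoms of $\Xi^\phi_{c,r}$. By unique ergodicity,
$$k=S_t\phi(y)+O(1)=(1+o(1))\,\bar\phi\,t .$$
Therefore $k\mu(U_n)=(1+o(1))|\mathcal E|\,\kappa r^3t$, and we conclude as in (I). This proves (c). ∎

*Proof of Corollary 2.* Take any sequence of balls $U_n$ with radii tending to $0$. The Poisson limit gives $F_{U_n}\Rightarrow1-e^{-t}$, and Theorem 1 gives $\tilde F_{U_n}\Rightarrow1-e^{-t}$. The limit is a continuous distribution function, so both convergences are uniform in $t$. Since the centres were arbitrary, the first assertion follows. For the examples, take $\phi_0=0$ in (b), and in (c) take for $\phi_0$ a constant so large that $\phi_0+\varphi>0$ with positive probability. ∎
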